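\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\title[Wolff's tangency problem]{A note on Wolff's circle tangency problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
Wolff proved that two mutually separated families of $N$ circles have $O(N^{3/2+\eps})$ essentially distinct $\delta$-tangencies. We prove the bound $O(\delta^{-\eps}N^{4/3})$, in which the exponent $4/3$ is optimal. The result holds for all cinematic families of $C^{2}$ curves, and it settles a question recorded by Zahl.

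As a consequence, $N$ circles have $O(N^{4/3+\eps})$ points of tangency, provided that the circles and the points are polynomially separated. Under a similar hypothesis we obtain the sharp bound for incidences between points and parabolas.

For parabolas, the problem can be restated using the duality between horizontal and conical lines, which F\"assler and Orponen used to study Kakeya sets of $SL(2)$ lines. Our proof is an entropy argument along a staircase of anisotropic scales.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This note determines, up to a factor $\delta^{-\eps}$, how many $\delta$-tangencies a family of circles can have. The only feature of circles that matters is the following one. We write $\|w\| := \|w\|_{\infty} + \|w'\|_{\infty} + \|w''\|_{\infty}$.

\begin{definition}[Cinematic families] Let $K \geq 1$. A set $\cF \subset C^{2}([0,1])$ is \emph{$K$-cinematic} if $\|f\| \leq K$ for all $f \in \cF$, and every difference $w = f - g$ with $f,g \in \cF$ satisfies
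\begin{equation}\label{cine} |w(t)| + |w'(t)| + |w''(t)| \geq \|w\|/K, \qquad t \in [0,1]. \end{equation}
\end{definition}

Bounded sets of quadratic polynomials are cinematic. So are, after localisation, arcs of circles with radii in $[1,2]$, see \cite{PYZ,Z}.

A \emph{contact element} is a point $p = (t,x,v) \in [0,1] \times \R^{2}$. A function $f$ is \emph{$\delta$-tangent} to $p$ if $|f(t) - x| \leq K\delta$ and $|f'(t) - v| \leq K\sqrt{\delta}$. A set of contact elements is \emph{$\delta$-incomparable} if
\begin{displaymath} |t - \tilde{t}| + |v - \tilde{v}| + |\tilde{x} - x - v(\tilde{t} - t)|^{1/2} \geq \sqrt{\delta} \end{displaymath}
for all distinct members $(t,x,v)$ and $(\tilde{t},\tilde{x},\tilde{v})$. Up to constants, these are Wolff's notions of tangency and incomparability for the $\delta \times \sqrt{\delta}$ rectangle with centre $(t,x)$ and slope $v$. Our main result reads as follows.

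\begin{thm}\label{main} Let $\cF$ be $K$-cinematic, and let $W,B \subset \cF$ be finite sets with $\|f - g\| \geq 1/K$ for all $f \in W$, $g \in B$. Let $\delta \in (0,1]$ and $\mu,\nu \geq 1$. Let $P$ be a $\delta$-incomparable set of contact elements, each $\delta$-tangent to at least $\mu$ members of $W$ and at least $\nu$ members of $B$. Then, for every $\eps > 0$,
\begin{displaymath} |P| \lesssim_{K,\eps} \delta^{-\eps} \left( \frac{|W|}{\mu} + \frac{|B|}{\nu} \right)^{4/3}. \end{displaymath}
\end{thm}

The exponent cannot be lowered. If $W$ and $B$ are $\delta$-nets in two separated unit balls of quadratic polynomials, then one can have $|W| \sim |B| \sim \delta^{-3}$, $\mu \sim \nu \sim \delta^{-3/2}$, and $|P| \sim \delta^{-2}$.

\begin{remark} With exponent $3/2$, the estimate for circles is due to Wolff \cite{W2}, who built on \cite{CEGSW}. Pramanik, Yang, and Zahl \cite{PYZ} extended it to cinematic $C^{2}$ curves. Zahl \cite[Section 1.6]{Z} notes that three independent methods give $3/2$, that the best construction gives $4/3$, and that it is unknown whether $3/2$ is sharp. Theorem \ref{main} closes this gap. As far as we know, $4/3$ had only been reached for \emph{well-spaced} circles, by Maldague and Ortiz \cite{MO}, using decoupling. \end{remark}

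Theorem \ref{main} also bears on the problem of counting exact tangencies, posed in \cite{W1}. We identify a circle with the point of $\R^{3}$ formed by its centre and radius.

\begin{cor}\label{corCircles} Let $A \geq 1$. Consider $N$ circles which form an $N^{-A}$-separated subset of $B(0,N^{A}) \subset \R^{3}$ and have radii at least $N^{-A}$. Let $Z \subset \R^{2}$ be an $N^{-A}$-separated set, and assume that two of the circles are tangent at each point of $Z$. Then
\begin{displaymath} |Z| \lesssim_{A,\eps} N^{4/3 + \eps}, \qquad \eps > 0. \end{displaymath}
\end{cor}

\begin{remark} The corollary counts all the points of tangency if the centres and radii are rational numbers of height $N^{O(1)}$. It is sharp already in this case, see Remark \ref{remSharp}. We do \emph{not} know how to remove the separation hypotheses. Without them, the best exponent known to us is $3/2$, see \cite{ESZ}, and $25/18$ for well-spaced circles \cite{MO}. \end{remark}

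\begin{remark}[Localisation]\label{remLoc} By \eqref{cine}, the \emph{dual point}
\begin{displaymath} f^{\ast} := (f(0),f'(0),f''(0)) \end{displaymath}
defines a bi-Lipschitz embedding $\cF \to \R^{3}$. Let $F \subset \cF$ be finite, and let $0 < \rho \leq 2K$. Sort $F$ into classes according to the cube of side $c_{K}\rho$ containing $f^{\ast}$, where $c_{K} > 0$ is small. Any $f,g \in F$ with $\|f - g\| \in [\rho,2\rho]$ then lie in a pair of classes $(W,B)$ whose mutual distances all belong to $[\rho/2,3\rho]$. Each class occurs in $O(1)$ such pairs, so
\begin{equation}\label{superadd} \sum_{(W,B)} (|W| + |B|)^{4/3} \lesssim |F|^{4/3}. \end{equation}
For $f_{0} \in W$, the rescaling $f \mapsto (f - f_{0})/\rho$ turns $(W,B)$ into a pair to which Theorem \ref{main} applies, with a constant depending only on $K$. \end{remark}

\subsection{Incidences between points and parabolas}

Up to logarithms, $m$ points and $n$ vertical parabolas have $O(m^{2/3}n^{2/3} + m^{6/11}n^{9/11} + m + n)$ incidences \cite{ANPPSS,AS,MT}. For separated configurations, Theorem \ref{main} gives the correct second term.

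\begin{cor}\label{corInc} Let $\Delta \in (0,\tfrac{1}{2}]$. Let $F$ be a $\Delta$-separated set of $n$ polynomials of degree at most $2$ and norm at most $1$. Let $X \subset [0,1] \times \R$ be a set of $m$ points whose first coordinates form a $\Delta$-separated set. Then the number $I$ of incidences between $X$ and the graphs of $F$ satisfies
\begin{displaymath} I \lesssim_{\eps} \Delta^{-\eps}\big(m^{2/3}n^{2/3} + m^{1/2}n^{5/6} + m + n\big), \qquad \eps > 0. \end{displaymath}
\end{cor}

The route from lenses to incidences is due to Tamaki and Tokuyama \cite{TT}, Sz\'ekely \cite{Sz}, and Aronov and Sharir \cite{AS}. Only the count of lenses is new.

\begin{proof}[Proof of Corollary \ref{corInc}] We first show that
\begin{equation}\label{weak} I \lesssim_{\eps} m^{2/3}n^{2/3} + m + \Delta^{-\eps}n^{4/3}. \end{equation}
Join consecutive points of $X$ along each graph. This gives at least $I - n$ edges. Group the edges with the same two endpoints into disjoint pairs, called \emph{lenses}, leaving at most one edge unpaired. The unpaired edges form a simple graph with at most $n^{2}$ crossings. By the crossing number inequality, there are $O(m^{2/3}n^{2/3} + m)$ of them.

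A lens consists of $f,g \in F$ and an interval $[t_{1},t_{2}]$ with $f - g = a(t - t_{1})(t - t_{2})$. At the cost of a factor $O(\log^{2}(1/\Delta))$, we may fix dyadic numbers $\rho,\ell \gtrsim \Delta$ and count the lenses with $\|f - g\| \in [\rho,2\rho]$ and $t_{2} - t_{1} \in [\ell,2\ell]$. Fix a pair $(W,B)$ from Remark \ref{remLoc}, rescale, and put $\delta := \ell^{2}$. Attach the contact element $(t_{1},f(t_{1}),f'(t_{1}))$ to each lens, and let $P$ be a maximal $\delta$-incomparable set of these elements.

Each lens can be assigned to some $(t,x,v) \in P$ with $|t - t_{1}| \leq \ell$ to which both $f$ and $g$ are $\delta$-tangent, for a suitable absolute $K$. The edges on one graph do not overlap, so each function occurs in $O(1)$ of the lenses assigned to a given element. An element with $\sim k$ lenses is therefore $\delta$-tangent to $\gtrsim k$ members of both $W$ and $B$. By Theorem \ref{main}, the number of lenses is
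\begin{displaymath} \lesssim \sum_{k \text{ dyadic}} k \cdot \delta^{-\eps}\big((|W| + |B|)/k\big)^{4/3} \lesssim \Delta^{-2\eps}(|W| + |B|)^{4/3}. \end{displaymath}
Now \eqref{weak} follows from \eqref{superadd}.

If $n \leq m$, then \eqref{weak} suffices. If $n > m^{3}/4$, then $I \lesssim mn^{2/3} + n \lesssim n$, since three points lie on at most one graph. Otherwise put $r := (n/m)^{1/2}$. View $F$ as a set of points in $\R^{3}$, and view $(t,x) \in X$ as the plane $\{f : f(t) = x\}$. Matou\v{s}ek's partition theorem \cite{Ma} splits $F$ into $\sim r^{3}$ classes, each of size $\sim n/r^{3}$ and at least $2$. Each class lies in a relatively open simplex, and every plane meets, without containing them, only $O(r^{2})$ of the simplices. At most two of our planes contain a given simplex. So, if $m_{i}$ planes meet the $i$th simplex, then $\sum m_{i} \lesssim mr^{2}$. We apply \eqref{weak} to each class and use H\"older's inequality:
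\begin{displaymath} I \lesssim m^{2/3}n^{2/3}r^{1/3} + mr^{2} + \Delta^{-\eps}n^{4/3}/r \lesssim \Delta^{-\eps}m^{1/2}n^{5/6} + n. \qedhere \end{displaymath}
\end{proof}

\begin{remark} The term $m^{1/2}n^{5/6}$ is attained by an example of Elekes \cite{El}. Take the integer points of $[1,k] \times [1,3k^{2}l]$ and the polynomials $at^{2} + bt + c$ with positive integer coefficients $a \leq l$, $b \leq kl$, $c \leq k^{2}l$, and rescale. \end{remark}

\subsection{Ingredients of the proof}

For parabolas, the problem can be restated using the duality with which F\"assler and Orponen \cite{FO} treated Kakeya sets of $SL(2)$ lines. They identify the horizontal line $\{(as + b,s,\tfrac{b}{2}s + c) : s \in \R\}$ of the Heisenberg group with the point $(a,b,c)$. The slices of a union of such lines then become projections of a set in $\R^{3}$ along \emph{conical} lines. The change of variables $(x_{1},x_{2},x_{3}) \mapsto (x_{2},x_{3} + \tfrac{1}{2}x_{1}x_{2},x_{1})$ takes the line above to the curve
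\begin{displaymath} \{(s,f(s),f'(s)) : s \in \R\}, \qquad f(s) = \tfrac{a}{2}s^{2} + bs + c. \end{displaymath}
Thus, tangencies of parabolas are intersections of horizontal lines, and Theorem \ref{main} is a Kakeya-type lower bound for $P$. The slices of $P$ are governed by the restricted projections $f^{\ast} \mapsto (f(t),f'(t))$. (A related link between circle tangencies and projections to lines appears in \cite{KOV}.)

The first ingredient of the proof is a dichotomy. At a given pair of scales, either the projection determines the dual point or it does not. In the first case the curves behave like straight lines. An entropy form of the K\H{o}v\'ari--S\'os--Tur\'an argument then gives the right gain in each small step of a staircase of scales. In the second case a fibre of the projection contains two dual points. These produce a new tangency, between curves with identical statistics, and for such tangencies the curvature can be frozen at a negligible cost.

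The second ingredient is the bookkeeping of anisotropic scales. Branching functions for boxes in the space of point-line pairs were used by Cohen, Pohoata, and Zakharov \cite{CPZ}. The passage to uniform subsets is standard, see for instance \cite{KS}. The proof of Theorem \ref{main} uses no outside results except the basic inequalities for Shannon entropy.

\section{Proofs concerning circles}

Here we deduce Corollary \ref{corCircles} from Theorem \ref{main}. We begin with a version for cinematic families.

\begin{proposition}\label{propExact} Let $\Delta \in (0,\tfrac{1}{2}]$, and let $F$ be a $\Delta$-separated $K$-cinematic family. Let $P \subset [0,1] \times \R^{2}$ be $\Delta$-separated in the Euclidean metric. Assume that each $p \in P$ equals $(t,f(t),f'(t))$ for at least two functions $f \in F$. Then $|P| \lesssim_{K,\eps} \Delta^{-\eps}|F|^{4/3}$. \end{proposition}

\begin{proof} Choose two functions for each $p \in P$. Losing a factor $O(\log(1/\Delta))$, we may assume that their distance always lies in $[\rho,2\rho]$. By \eqref{superadd}, it suffices to treat one pair $(W,B)$ from Remark \ref{remLoc}. The rescaling acts on contact elements by
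\begin{displaymath} (t,x,v) \mapsto \big(t,(x - f_{0}(t))/\rho,(v - f_{0}'(t))/\rho\big). \end{displaymath}
The inverse of this map is $O(1)$-Lipschitz. So the images of the relevant elements are $\gtrsim \Delta$ apart. They also lie in a bounded set, and hence they are $\delta$-incomparable for some $\delta \sim \Delta^{2}$. Apply Theorem \ref{main} with $\mu = \nu = 1$. \end{proof}

\begin{proof}[Proof of Corollary \ref{corCircles}] Write $e(t) := (\cos \pi t,\sin \pi t)$. To a circle with centre $y$ we associate the two functions $h(t) = y \cdot e(t) + r$, where $r$ is plus or minus the radius. They lie in the span of $\{1,\cos \pi t,\sin \pi t\}$. The Wronskian of this basis is a non-zero constant, so the unit ball of the span is cinematic.

Suppose that two circles are tangent at $z$, internally or externally, with common normal $e(t)$, $t \in [0,1]$. For suitable signs, $z = y_{i} + r_{i}e(t)$ for $i = 1,2$. Therefore
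\begin{displaymath} h_{1}(t) = h_{2}(t) = z \cdot e(t) \quad \text{and} \quad h_{1}'(t) = h_{2}'(t) = z \cdot e'(t). \end{displaymath}
The point $z$ is an $O(N^{A})$-Lipschitz function of this common contact element. After dividing all the functions by a constant times $N^{A}$, we may apply Proposition \ref{propExact} with $\Delta \gtrsim N^{-O(A)}$. \end{proof}

\begin{remark}\label{remSharp} The usual lattice example shows that Corollary \ref{corCircles} is sharp. Take the $N \sim n^{3}$ circles with integer centres in $[-2n,2n]^{2}$ and integer radii in $[n,3n]$. There are $n^{1 - o(1)}$ integers $k \in [n/2,n]$ which are hypotenuses of primitive Pythagorean triples $(a,b,k)$. Fix one triple for each $k$. Let $y \in [-n,n]^{2}$ be an integer point, and let $r \in [n,n + k)$ be coprime to $k$. The circles $(y,r)$ and $(y - (a,b),r + k)$ are tangent at $y + \tfrac{r}{k}(a,b)$. These $n^{4 - o(1)}$ points are distinct. \end{remark}

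\section{Proofs concerning $\delta$-tangencies}

It is enough to prove Theorem \ref{main} for $\mu = \nu = 1$. Indeed, assume $P \neq \emptyset$, and keep the members of $W$ and $B$ independently with probabilities $1/\mu$ and $1/\nu$. Each $p \in P$ remains tangent to both samples with probability at least $(1 - 1/e)^{2}$. Apply the special case to the samples and take expectations.

Suppose that the special case fails for some $K$ and $\eps_{0} > 0$. We always have $|P| \lesssim \delta^{-2}$, since $P$ is bounded and $\delta$-incomparable. Hence there is a sequence of configurations with $\delta \to 0$ and
\begin{equation}\label{counter} |P| \geq \delta^{-\eps_{0}}(|W| + |B|)^{4/3} > 0. \end{equation}
We suppress the index of the sequence, and take all limits along a fixed non-principal ultrafilter. Implicit constants do not depend on $\delta$. An event holds \emph{with high probability} if its probability tends to $1$.

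\subsection{Entropy}

For each element of $P$, fix functions in $W$ and in $B$ which are $\delta$-tangent to it. Let $\omega \in P$ be uniformly distributed, let $T$ be its first coordinate, and let $f \in W$ and $g \in B$ be its two functions. For a random variable $U$ with $\delta^{-O(1)}$ values, we put
\begin{displaymath} H(U) := \lim \frac{\text{Shannon entropy of } U}{\log(1/\delta)}. \end{displaymath}
Conditional entropy and mutual information are normalised in the same way, and they obey the usual rules. We write $U \preceq V$ if $H(U \,|\, V) = 0$. If, on an event of high probability, each value of $V$ leaves $O(\delta^{-\eps})$ possibilities for $U$, then $H(U \,|\, V) \leq \eps$.

Write $[y]_{a} := \lfloor y/\delta^{a} \rfloor$, coordinatewise for vectors, and $t_{\tau} := \delta^{\tau}[T]_{\tau}$. For $e \geq 0$ and $0 \leq \tau \leq b$, define
\begin{align*} Q(e) & := [f^{\ast}]_{e}, \\ C(\tau,b) & := \big([T]_{\tau},\,[f(t_{\tau})]_{\tau + b},\,[f'(t_{\tau})]_{b},\,Q(b - \tau)\big). \end{align*}
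By \eqref{cine}, $Q(e)$ specifies $f$ up to $O(\delta^{e})$ in norm. By Taylor's formula, $C(\tau,b)$ specifies $f$ up to $O(\delta^{\tau + b})$, and $f'$ up to $O(\delta^{b})$, within distance $O(\delta^{\tau})$ of $T$. The same formula gives
\begin{equation}\label{nest} C(\tau,b) \preceq \big(C(\tau',b'),Q(b - \tau)\big) \qquad \text{if } \tau \leq \tau' \text{ and } b \leq b'. \end{equation}
Clearly also
\begin{equation}\label{Qlip} Q(e) \preceq Q(e + h) \quad \text{and} \quad H(Q(e + h) \,|\, Q(e)) \leq 3h, \qquad h \geq 0. \end{equation}
For $c \geq 0$ we abbreviate
\begin{displaymath} D_{c}(\theta) := C(\theta,c + \theta) \quad \text{and} \quad D(\theta) := D_{0}(\theta). \end{displaymath}
By \eqref{nest}, $D_{c}(\theta) \preceq D_{c}(\theta')$ for $\theta \leq \theta'$. In the language of the introduction, $D(\theta)$ records a slice and the projection of $f^{\ast}$ to it. Given $D(\theta)$, the variable $Q(e)$ records the position of $f^{\ast}$ in the fibre.

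We call $[T]_{\tau}$, $Q(e)$, $C(\tau,b)$, and their analogues for $g$, the \emph{basic variables}.

\begin{lemma}\label{uniform} After replacing $P$ by a subset of proportion $\delta^{o(1)}$, the following holds. Let $U,V$ be finite tuples of basic variables with $H(U \,|\, V) > 0$. Let $\tilde{\omega}$ be a conditionally independent copy of $\omega$ given $V$, and let $A(\omega)$ be any set of $O(1)$ values. Then $U(\tilde{\omega}) \notin A(\omega)$ with high probability. \end{lemma}

\begin{proof} Define $\iota_{U}(\omega)$ by requiring that the level set of $U$ containing $\omega$ has probability $\delta^{\iota_{U}(\omega)}$. We will arrange that $\iota_{U} \to H(U)$ in probability for every tuple $U$. Since $\iota_{U}$ is bounded, and its mean is the normalised entropy, it suffices to make $\iota_{U}$ asymptotically constant.

List the tuples with rational parameters, and consider the first $M$ of them. Put $L := C\log(1/\delta)$ for a large constant $C$. By pigeonholing, there is $P' \subset P$ with $|P'| \geq L^{-M}|P|$ such that, for each of these tuples $U$, the level sets meeting $P'$ have sizes in some range $[k_{U},2k_{U}]$. There are at most $|P|/k_{U}$ such level sets. Those with fewer than $L^{-M - 1}k_{U}$ points in $P'$ cover at most a proportion $1/L$ of $P'$. We replace $P$ by $P'$ and let $M \to \infty$ slowly. This handles rational parameters.

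If the parameters of $U$ and $U'$ differ by at most $\eps$, then each of them leaves $\delta^{-O(\eps)}$ possibilities for the other. Hence $|\iota_{U} - \iota_{U'}| = O(\eps)$ with high probability. This handles real parameters.

It follows that, with high probability, the value $U(\tilde{\omega})$ has conditional probability at most $\delta^{H(U|V)/2}$ given $V$. The values in $A(\omega)$ with this property have total conditional probability $o(1)$. \end{proof}

From now on $P$ is this subset, and \eqref{counter} holds with $\eps_{0}/2$ in place of $\eps_{0}$. Put
\begin{displaymath} S(\theta) := H([T]_{\theta} \,|\, f) \quad \text{and} \quad R(\theta) := H([T]_{\theta} \,|\, g). \end{displaymath}
These functions are non-decreasing and $1$-Lipschitz, and they vanish at $0$. They count the tangencies on a typical curve of $W$ and of $B$ at resolution $\delta^{\theta}$. Our goal is
\begin{equation}\label{goal} H(D(\tfrac{1}{2})) \geq 4\min\{S(\tfrac{1}{2}),R(\tfrac{1}{2})\}. \end{equation}
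We say that a function \emph{grows at $\theta$} if its value at every $\theta' > \theta$ exceeds its value at $\theta$.

\subsection{One step}

\begin{definition} Let $c \geq 0$ and $\gamma > 0$. Let $\tilde{g} \in \cF$ be a random function with $\delta^{-O(1)}$ values, possibly defined on an extension of the probability space, and write $w := f - \tilde{g}$. We call $\tilde{g}$ a \emph{$(c,\gamma)$-partner} if, for each $\eps > 0$, with high probability
\begin{displaymath} \delta^{c + \eps} \leq \|w\| \lesssim \delta^{c}, \qquad |w'(T)| \lesssim \delta^{c + \gamma}, \qquad |w(T)| \lesssim \delta^{c + 2\gamma}. \end{displaymath}
\end{definition}

For example, $g$ is a $(0,\tfrac{1}{2})$-partner. In the next two lemmas, $\tilde{g}$ is a $(c,\gamma)$-partner, $Y = Q(e)$ for some $e \geq 0$, and
\begin{equation}\label{Rtilde} \tilde{R}(\theta) := H([T]_{\theta} \,|\, \tilde{g},Y). \end{equation}
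The first lemma says that moving the point of tangency along $\tilde{g}$ changes the slope of $f$.

\begin{lemma}\label{slope} If $0 \leq \sigma \leq \varphi < \varphi' \leq \gamma$, then
\begin{displaymath} H\big(C(\sigma,c + \varphi') \,|\, D_{c}(\varphi),Y\big) \geq \tilde{R}(\varphi') - \tilde{R}(\varphi). \end{displaymath}
\end{lemma}

\begin{proof} The three upper bounds for $w$ give $D_{c}(\varphi) \preceq (\tilde{g},[T]_{\varphi})$. So the left hand side is at least $H(C(\sigma,c + \varphi') \,|\, \tilde{g},[T]_{\varphi},Y)$, and it suffices to prove
\begin{equation}\label{recoverT} [T]_{\varphi'} \preceq \big(\tilde{g},C(\sigma,c + \varphi')\big). \end{equation}
Fix $\eps \in (0,\gamma)$. Consider two outcomes $(f_{1},T_{1})$ and $(f_{2},T_{2})$ which satisfy the partner inequalities and have the same values of $\tilde{g}$ and $C(\sigma,c + \varphi')$. Then $|f_{1}'(T_{2}) - f_{2}'(T_{2})| \lesssim \delta^{c + \varphi'}$, so $w_{1} := f_{1} - \tilde{g}$ satisfies
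\begin{displaymath} |w_{1}'(T_{1})| + |w_{1}'(T_{2})| \lesssim \delta^{c + \varphi'}. \end{displaymath}
Moreover $|w_{1}(T_{1})| + |w_{1}'(T_{1})| = o(\|w_{1}\|)$. By \eqref{cine}, we have $|w_{1}''| \gtrsim \|w_{1}\| \geq \delta^{c + \eps}$ within distance $1/(4K)$ of $T_{1}$, and $w_{1}''$ has constant sign there. Hence either $|T_{1} - T_{2}| > 1/(4K)$ or $|T_{1} - T_{2}| \lesssim \delta^{\varphi' - \eps}$. This leaves $O(\delta^{-\eps})$ possibilities for $[T]_{\varphi'}$, and \eqref{recoverT} follows. \end{proof}

\begin{lemma}\label{step} Let $\sigma \geq 0$ and $h > 0$. Assume that $\sigma + h \leq \varphi \leq \gamma - h$ and $e \geq c + \varphi + h - \sigma$. Write $b := c + \varphi$.
\begin{itemize}
\item[(a)] If $\tilde{R}$ grows at $\varphi$, then
\begin{displaymath} H(C(\sigma + h,b),Y) - H(C(\sigma,b),Y) \geq 2\big(S(\sigma + h) - S(\sigma)\big). \end{displaymath}
\item[(b)] If $S$ grows at $\sigma$, then
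\begin{displaymath} H(C(\sigma,b + h),Y) - H(C(\sigma,b),Y) \geq 2\big(\tilde{R}(\varphi + h) - \tilde{R}(\varphi)\big). \end{displaymath}
\end{itemize}
\end{lemma}

\begin{proof} Put
\begin{displaymath} G := (C(\sigma,b),Y), \qquad \Pi := C(\sigma + h,b), \qquad \Lambda := C(\sigma,b + h). \end{displaymath}
By \eqref{nest}, the left hand sides of (a) and (b) equal $H(\Pi \,|\, G)$ and $H(\Lambda \,|\, G)$. For $0 < k \leq h$, we have
\begin{align} H([T]_{\sigma + k} \,|\, \Lambda,G) & \geq S(\sigma + k) - S(\sigma), \label{freeT} \\ H(C(\sigma,b + k) \,|\, \Pi,G) & \geq \tilde{R}(\varphi + k) - \tilde{R}(\varphi). \label{freeV} \end{align}
The first bound holds because $(\Lambda,G) \preceq (f,[T]_{\sigma})$. The second follows from Lemma \ref{slope}, because $(\Pi,G) \preceq (D_{c}(\varphi),Y)$ by \eqref{nest}.

Given $G$, we may regard $\Pi$ as a point and $\Lambda$ as a line through it. To see this, fix for each value of $G$ a function $f_{0} \in W$ compatible with that value, and set
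\begin{displaymath} u(s) := \delta^{-\sigma - b}(f - f_{0})(t_{\sigma} + \delta^{\sigma}s). \end{displaymath}
The numbers $x := u(0)$ and $v := u'(0)$ are bounded, and $|u''| \lesssim \delta^{e + \sigma - b} \leq \delta^{h}$. With $t := (T - t_{\sigma})/\delta^{\sigma}$ and $y := u(t)$, we get
\begin{equation}\label{incidence} y = x + tv + O(\delta^{h}). \end{equation}
Given $G$, the variables $\Pi$ and $[(t,y)]_{h}$ determine each other up to $O(1)$ possibilities. The same is true of $\Lambda$ and $[(x,v)]_{h}$.

We now prove (b). Take a conditionally independent copy of $\omega$ given $(\Lambda,G)$, and mark its variables with a tilde. Let $0 < \eps < h$. Since $S$ grows at $\sigma$, Lemma \ref{uniform} and \eqref{freeT} show that $|t - \tilde{t}| \geq \delta^{\eps}$ with high probability. In that event the two points determine $(x,v)$ up to $O(\delta^{h - \eps})$, by \eqref{incidence}. Letting $\eps \to 0$, we obtain $\Lambda \preceq (\Pi,\tilde{\Pi},G)$. Conditional independence now gives
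\begin{displaymath} H(\Lambda \,|\, G) = I(\Lambda;\Pi,\tilde{\Pi} \,|\, G) \leq 2I(\Lambda;\Pi \,|\, G) = 2H(\Lambda \,|\, G) - 2H(\Lambda \,|\, \Pi,G). \end{displaymath}
Thus $H(\Lambda \,|\, G) \geq 2H(\Lambda \,|\, \Pi,G)$, and (b) follows from \eqref{freeV}.

Part (a) is dual. Take a conditionally independent copy given $(\Pi,G)$. If $|v - \tilde{v}| < \delta^{\eps}$, then $|x - \tilde{x}| \lesssim \delta^{\eps}$ by \eqref{incidence}. This leaves, given $\omega$, only $O(1)$ possibilities for the copy of $C(\sigma,b + \eps)$. Since $\tilde{R}$ grows at $\varphi$, Lemma \ref{uniform} and \eqref{freeV} therefore show that $|v - \tilde{v}| \geq \delta^{\eps}$ with high probability. The two lines then determine $(t,y)$ up to $O(\delta^{h - \eps})$, so $\Pi \preceq (\Lambda,\tilde{\Lambda},G)$. As before, $H(\Pi \,|\, G) \geq 2H(\Pi \,|\, \Lambda,G)$, and (a) follows from \eqref{freeT}. \end{proof}

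\subsection{Staircases}

The next lemma arranges such steps into a path.

\begin{lemma}\label{stairs} Let $S_{1},S_{2}$ be continuous non-decreasing functions on $[\alpha,\beta]$ which vanish at $\alpha$. Let $\eta > 0$, and assume that $S_{2} \leq S_{1} + \eta$ and $m := \min\{S_{1}(\beta),S_{2}(\beta)\} > 4\eta$. Then there exist $h \in (0,\eta]$ and points $(\sigma_{i},\varphi_{i})$, $0 \leq i \leq n$, with the following properties.
\begin{itemize}
\item[(i)] $\alpha \leq \sigma_{i}$ and $\sigma_{i} + h \leq \varphi_{i} \leq \beta - h$.
\item[(ii)] From $i$ to $i + 1$, one coordinate increases by at most $h$ and the other stays fixed. If $\sigma_{i}$ stays fixed, then $S_{1}$ grows at $\sigma_{i}$. If $\varphi_{i}$ stays fixed, then $S_{2}$ grows at $\varphi_{i}$.
\item[(iii)] The numbers $M_{i} := S_{1}(\sigma_{i}) + S_{2}(\varphi_{i})$ satisfy
\begin{displaymath} M_{0} = 3\eta, \qquad M_{n} \geq 2m - 5\eta, \qquad M_{i} \leq 2S_{1}(\sigma_{i}) + 3\eta. \end{displaymath}
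\end{itemize}
\end{lemma}

\begin{proof} Let $k \geq 1$ be the largest integer with $(k + 3)\eta < m$. For $0 \leq l \leq k$, let $\tau_{l}$ be the last point where $S_{1} = l\eta$, and let $\theta_{l}$ be the last point where $S_{2} = (l + 3)\eta$. Then $S_{1}$ grows at $\tau_{l}$, $S_{2}$ grows at $\theta_{l}$, and $\theta_{k} < \beta$. Also $\tau_{l} < \theta_{l - 1}$ for $l \geq 1$, because $S_{1}(\theta_{l - 1}) \geq (l + 1)\eta$. Subdivide the path
\begin{displaymath} (\tau_{0},\theta_{0}) \to (\tau_{1},\theta_{0}) \to (\tau_{1},\theta_{1}) \to \ldots \to (\tau_{k},\theta_{k}) \end{displaymath}
into sufficiently short steps. \end{proof}

We first treat a partner with the same statistics as $f$.

\begin{proposition}\label{symmetric} Let $\tilde{g}$ be a $(c,\gamma)$-partner such that $H([T]_{\theta} \,|\, \tilde{g}) = S(\theta)$ for all $\theta \leq \gamma$. Then
\begin{displaymath} H(D_{c}(\gamma)) - H(D_{c}(\alpha)) \geq 4\big(S(\gamma) - S(\alpha)\big), \qquad 0 \leq \alpha \leq \gamma. \end{displaymath}
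\end{proposition}

\begin{proof} Fix $\kappa > 0$, put $Y := Q(c + \kappa)$, and define $\tilde{R}$ by \eqref{Rtilde}. On $[0,\gamma]$, the function
\begin{displaymath} S(\theta) - \tilde{R}(\theta) = I([T]_{\theta};Y \,|\, \tilde{g}) \end{displaymath}
is non-decreasing. It takes values in $[0,3\kappa]$, by \eqref{Qlip} and because $Q(c) \preceq \tilde{g}$.

We claim that on every interval $[\alpha',\beta'] \subset [0,\gamma]$ of length at most $\kappa$,
\begin{equation}\label{window} H(D_{c}(\beta'),Y) - H(D_{c}(\alpha'),Y) \geq 4\big(\tilde{R}(\beta') - \tilde{R}(\alpha')\big). \end{equation}
We may assume that the right hand side is positive. Apply Lemma \ref{stairs}, with a small $\eta$, to $S_{1} := S - S(\alpha')$ and $S_{2} := \tilde{R} - \tilde{R}(\alpha') \leq S_{1}$. Since $\varphi_{i} + h - \sigma_{i} \leq \kappa$, Lemma \ref{step} applies to every step, with the length of the step in place of $h$. Writing $C_{i} := C(\sigma_{i},c + \varphi_{i})$, we obtain
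\begin{displaymath} H(C_{n},Y) - H(C_{0},Y) \geq 2(M_{n} - M_{0}) \geq 4S_{2}(\beta') - 16\eta. \end{displaymath}
By \eqref{nest}, $D_{c}(\alpha') \preceq (C_{0},Y)$ and $C_{n} \preceq (D_{c}(\beta'),Y)$. Letting $\eta \to 0$ proves \eqref{window}.

Now sum \eqref{window} over a partition of $[\alpha,\gamma]$. The same $Y$ serves for all the intervals, so the sum telescopes. Since $H(Y \,|\, D_{c}(\gamma)) \leq 3\kappa$, we get
\begin{displaymath} H(D_{c}(\gamma)) - H(D_{c}(\alpha)) \geq 4\big(S(\gamma) - S(\alpha)\big) - 15\kappa. \end{displaymath}
Let $\kappa \to 0$. \end{proof}

We return to the original partner $g$. The functions $S$ and $R$ may grow at very different scales, and then the curvature cannot be frozen cheaply. This is where the dichotomy enters.

\begin{proposition}\label{block} Let $[\alpha,\beta] \subset [0,\tfrac{1}{2}]$ and $\eta > 0$. Assume that $R - R(\alpha) \leq S - S(\alpha) + \eta$ on $[\alpha,\beta]$, and put $m := \min\{S(\beta) - S(\alpha),R(\beta) - R(\alpha)\}$. Then
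\begin{displaymath} H(D(\beta)) - H(D(\alpha)) \geq 4m - 22\eta. \end{displaymath}
\end{proposition}

\begin{proof} We may assume that $m > 4\eta$. Apply Lemma \ref{stairs} to $S_{1} := S - S(\alpha)$ and $S_{2} := R - R(\alpha)$. By (iii), it suffices to show that
\begin{equation}\label{blockGoal} H(D(\beta)) \geq H(D(\alpha)) + 2M_{n} - 12\eta. \end{equation}
Write $C_{i} := C(\sigma_{i},\varphi_{i})$ and $e_{i} := \varphi_{i} + h - \sigma_{i}$. Call $i \in \{0,\ldots,n\}$ \emph{good} if $Q(e_{i}) \preceq D(\varphi_{i})$, and \emph{bad} otherwise.

\emph{A final run of good indices.} Assume that $k,\ldots,n$ are good, and that $Q(c) \preceq D(\varphi_{k})$ for some $c \geq 0$. We claim that
\begin{equation}\label{goodRun} H(D(\beta)) \geq H(C_{k},Q(c)) + 2(M_{n} - M_{k}). \end{equation}
For $i \geq k$, put $Y_{i} := Q(\max\{c,e_{k},\ldots,e_{i}\})$. Then $Y_{i} \preceq D(\varphi_{i}) \preceq (g,[T]_{\varphi_{i}})$. Hence the function $\theta \mapsto H([T]_{\theta} \,|\, g,Y_{i})$ has the same increments as $R$ for $\theta \geq \varphi_{i}$. Lemma \ref{step}, applied with the $(0,\tfrac{1}{2})$-partner $g$, gives
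\begin{displaymath} H(C_{i + 1},Y_{i + 1}) \geq H(C_{i + 1},Y_{i}) \geq H(C_{i},Y_{i}) + 2(M_{i + 1} - M_{i}), \qquad k \leq i < n. \end{displaymath}
Since $n$ is good, \eqref{nest} shows that $(C_{n},Y_{n}) \preceq D(\varphi_{n}) \preceq D(\beta)$. This proves \eqref{goodRun}. If all the indices are good, then \eqref{blockGoal} follows by taking $k = c = 0$, since $D(\alpha) \preceq C_{0}$.

\emph{The last bad index.} Otherwise, let $j$ be the largest bad index. By \eqref{Qlip}, the function $e \mapsto H(Q(e) \,|\, D(\varphi_{j}))$ is continuous and non-decreasing. It vanishes at $0$, but not at $e_{j}$. Let $c \in [0,e_{j})$ be its last zero, and put $\gamma := \sigma_{j} - h$. Then
\begin{displaymath} Q(c) \preceq D(\varphi_{j}) \quad \text{and} \quad c + \gamma < \varphi_{j}. \end{displaymath}
Define $E := D_{c}(\gamma)$ if $\gamma > \alpha$, and $E := D(\alpha)$ otherwise. We claim that
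\begin{equation}\label{badPart} H(E) \geq H(D(\alpha)) + 4S_{1}(\sigma_{j}) - 4\eta \geq H(D(\alpha)) + 2M_{j} - 10\eta. \end{equation}
The second inequality follows from (iii). The first is trivial if $\gamma \leq \alpha$, because then $S_{1}(\sigma_{j}) \leq h \leq \eta$.

Assume that $\gamma > \alpha$. Let $(\tilde{f},\tilde{T})$ be a conditionally independent copy of $(f,T)$ given $(D(\varphi_{j}),Q(c))$. The difference $w := f - \tilde{f}$ satisfies
\begin{displaymath} \|w\| \lesssim \delta^{c}, \qquad |w'(T)| \lesssim \delta^{\varphi_{j}} \leq \delta^{c + \gamma}, \qquad |w(T)| \lesssim \delta^{2\varphi_{j}} \leq \delta^{c + 2\gamma}. \end{displaymath}
By the choice of $c$, we have $H(Q(c + \eps) \,|\, D(\varphi_{j}),Q(c)) > 0$ for every $\eps > 0$. Lemma \ref{uniform} therefore gives $\|w\| \geq \delta^{c + \eps}$ with high probability. So $\tilde{f}$ is a $(c,\gamma)$-partner. Moreover $|T - \tilde{T}| \leq \delta^{\varphi_{j}}$, whence
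\begin{displaymath} H([T]_{\theta} \,|\, \tilde{f}) = H([\tilde{T}]_{\theta} \,|\, \tilde{f}) = S(\theta), \qquad \theta \leq \gamma. \end{displaymath}
Proposition \ref{symmetric} yields $H(E) \geq H(D_{c}(\alpha)) + 4S_{1}(\gamma)$. Since $D(\alpha) \preceq D_{c}(\alpha)$ and $S_{1}(\gamma) \geq S_{1}(\sigma_{j}) - \eta$, this proves \eqref{badPart}.

It remains to join the two parts. If $j = n$, then $E \preceq D(\varphi_{n}) \preceq D(\beta)$ by \eqref{nest}, and \eqref{badPart} implies \eqref{blockGoal}. If $j < n$, then $E \preceq (C_{j + 1},Q(c))$ by \eqref{nest}, and $M_{j + 1} \leq M_{j} + \eta$. So \eqref{blockGoal} follows from \eqref{badPart}, and from \eqref{goodRun} with $k = j + 1$. \end{proof}

We can now finish the proof of the main result.

\begin{proof}[Proof of Theorem \ref{main}] For $\theta \leq \tfrac{1}{2}$, the variable $D(\theta)$ and its analogue for $g$ determine each other up to $O(1)$ possibilities. Hence Proposition \ref{block} also holds with $S$ and $R$ interchanged. In proving \eqref{goal}, we may therefore assume that $S(\tfrac{1}{2}) \geq R(\tfrac{1}{2})$.

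Consider the components of the open set $\{S < R\} \subset (0,\tfrac{1}{2})$. The Lipschitz function $R - S$ vanishes at their endpoints, so its maxima over the components have a finite sum. Let $k(\eta)$ be the number of components on which this maximum exceeds $\eta$. Then $\eta k(\eta) \to 0$ as $\eta \to 0$.

On the closures of these $k(\eta)$ components, we apply Proposition \ref{block} with $S$ and $R$ interchanged. There remain at most $k(\eta) + 1$ intervals. On each of them $S - R$ starts at $0$, stays at least $-\eta$, and ends at a non-negative value, so Proposition \ref{block} applies directly. In every case $m$ is the increment of $R$. Summing, we find
\begin{displaymath} H(D(\tfrac{1}{2})) \geq 4R(\tfrac{1}{2}) - 22\eta(2k(\eta) + 1). \end{displaymath}
Letting $\eta \to 0$ proves \eqref{goal}.

Finally, define
\begin{displaymath} r := \lim \frac{\log |P|}{\log(1/\delta)} = H(\omega) \quad \text{and} \quad q := \lim \frac{\log(|W| + |B|)}{\log(1/\delta)}. \end{displaymath}
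Since $P$ is $\delta$-incomparable, a given function is $\delta$-tangent to only $O(1)$ elements of $P$ above an interval of length $\sqrt{\delta}$. Thus $\omega \preceq (f,[T]_{1/2})$, which gives $S(\tfrac{1}{2}) \geq r - q$. In the same way $R(\tfrac{1}{2}) \geq r - q$. By \eqref{goal},
\begin{displaymath} r \geq H(D(\tfrac{1}{2})) \geq 4(r - q), \end{displaymath}
that is, $r \leq 4q/3$. But \eqref{counter} implies $r \geq 4q/3 + \eps_{0}/2$. This contradiction proves the theorem. \end{proof}

\end{document}
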